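\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}

\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\I}{\mathbb I}
\newcommand{\J}{\mathbb J}
\newcommand{\Ql}{\overline{\Q}_\ell}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\sH}{\mathscr H}
\newcommand{\sL}{\mathscr L}
\newcommand{\bD}{\mathbf D}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Sht}{\mathrm{Sht}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Tr}{\mathrm{Tr}}
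\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Ht}{\mathrm{Ht}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{bigtheorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Diagonal cycles and derivatives of triple product $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Gross--Kudla formula over function fields for derivatives of arbitrary even order. Let $\pi_1,\pi_2,\pi_3$ be unramified cuspidal representations of $\PGL_2$ in odd characteristic, not all induced from one quadratic extension. We show that the $r$-th central derivative of $L(\pi_1\times\pi_2\times\pi_3,s)$ is an explicit multiple of the self-intersection of the isotypic part of the diagonal in the triple product of the stack of shtukas with $r$ legs. The order of vanishing is arbitrary, so the formula includes the leading Taylor coefficient.

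The proof matches triple intersections of Hecke correspondences with Fourier coefficients of Garrett's Eisenstein series. The local identity comes from an action of $\mathbf e+\mathbf f\in\mathfrak{sl}_2$ on the homology of a union of Schubert varieties.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth, projective, geometrically connected curve of genus $g$ over a finite field $k$ of odd order $q$, and let $F=k(X)$. Fix three everywhere unramified cuspidal automorphic representations $\pi_1,\pi_2,\pi_3$ of $G=\PGL_2$ over $F$. Put $\Pi=\pi_1\boxtimes\pi_2\boxtimes\pi_3$, and write $L(\Pi,s)$ for the triple product $L$-function, of degree $8$.

\subsection{Summary}
Over $\Q$, Gross and Kudla \cite{GKu} conjectured that, when the root number is $-1$, the first central derivative of a triple product $L$-function is the height of a modified diagonal in the cube of a modular or Shimura curve; see also \cite{YZZ}. Over function fields one can ask about all derivatives, because shtukas may have any number of legs. Yun and Zhang \cite{YZ} proved the first formula of this kind, for Heegner--Drinfeld cycles. Its expected analogue for triple products has the form
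\begin{equation}\label{shape}
\sL^{(r)}(\Pi,1/2)\doteq\left\langle[\Delta^r]_\Pi,[\Delta^r]_\Pi\right\rangle,
\end{equation}
where $\Delta^r$ is the diagonal in the triple product of the stack of $G$-shtukas with $r$ legs. Up to isogeny, this is the case $\mathrm{SO}_3\times\mathrm{SO}_4$ of the higher arithmetic Gan--Gross--Prasad conjecture. We prove (\ref{shape}), with its exact constant, unless the three representations are induced from a common quadratic extension.

The closest earlier results come from the relative geometric Langlands program. Liu and Wang \cite{LW} relate higher derivatives to Clifford algebras acting on geometric periods, and Wang \cite{Wa} deduces an intersection formula for $\GL_n\times\GL_{n-1}$. That approach requires knowing the Clifford module, which is hard for periods that do not unfold. Chen and Wang \cite{CW} recently determined it for $\mathrm{SO}_n\times\mathrm{SO}_{n-1}$ over $\C$, on the neutral component of the space of irreducible de Rham local systems. They leave positive characteristic and the higher derivative formula for future work. Our proof does not use Hecke eigensheaves.

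\subsection{Precise statement of results}
Fix an even integer $r\geq0$. Let $S=\Sht_G^r$ be the stack of $G$-shtukas with $r$ legs \cite[\S5.2]{YZ}. It is a separated Deligne--Mumford stack, smooth of relative dimension $r$ over $X^r$. Write $S^{[n]}$ for its $n$-fold fiber product over $X^r$. Then $S^{[3]}$ has dimension $4r$, and the diagonal $\Delta^r\colon S\to S^{[3]}$ is a cycle of middle dimension.

Let $\sH$ be the unramified Hecke algebra of $G$, and let $\lambda_\pi\colon\sH\to\C$ be the character attached to $\pi$. The algebra $\sH^{\otimes3}$ acts on $H_c^{4r}(S^{[3]})$. We show in \S\ref{ss:cycles} that the eigenspace $H_c^{4r}(S^{[3]})_\Pi$ for $\lambda_\Pi=\bigotimes\lambda_{\pi_i}$ is finite dimensional, and that the intersection pairing on it is perfect. So there is a unique class $[\Delta^r]_\Pi$ in this eigenspace with
\[
\left\langle[\Delta^r]_\Pi,\alpha\right\rangle=\int_S(\Delta^r)^*\alpha\qquad\text{for all }\alpha\in H_c^{4r}(S^{[3]})_\Pi.
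\]
Normalize the $L$-function by
\[
\sL(\Pi,s)=q^{8(g-1)(s-\frac12)}L(\Pi,s).
\]
For a quadratic extension $K/F$ with character $\eta_K$, say that $\pi$ is \emph{$K$-dihedral} if $\pi\simeq\pi\otimes\eta_K$.

\begin{bigtheorem}\label{main}
Suppose there is no $K$ for which $\pi_1,\pi_2,\pi_3$ are all $K$-dihedral. Then for every even $r\geq0$,
\[
\left\langle[\Delta^r]_\Pi,[\Delta^r]_\Pi\right\rangle
=\frac{q^{6-6g}}{8(\log q)^r}\cdot\frac{\sL^{(r)}(\Pi,1/2)}{\prod_{i=1}^3L(\pi_i,\Ad,1)}.
\]
\end{bigtheorem}

\begin{remark}
The root number is $+1$, so the central derivatives of odd order vanish. For $r=0$ the theorem is the unramified function field version of the trilinear period formula of Harris--Kudla and Ichino \cite{HK,Ic}. In the excluded case, $L(\Pi,s)$ is a product of four Hecke $L$-functions of $K$.
\end{remark}

The diagonal cycles therefore detect the analytic rank, however large it is.

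\begin{corollary}\label{cor}
Under the same hypothesis, the self-intersection of $[\Delta^r]_\Pi$ is zero for even $r<\mathrm{ord}_{s=1/2}L(\Pi,s)$, and positive for all other even $r$.
\end{corollary}

\subsection{Questions}
We expect Theorem \ref{main} to hold for three $K$-dihedral representations as well, but we do not prove this. Our method would then need the contributions of singular quadratic forms. It would also be good to allow Iwahori level, where odd $r$ occurs. Finally, when $r$ is less than the order of vanishing, is the isotypic part of the diagonal trivial in the Chow group?

\subsection{Methods}
The intersection of $\Delta^r$ with a Hecke translate is the intersection of three Hecke correspondences in $S^{[2]}$. It decomposes according to ternary quadratic forms, and so do the Fourier coefficients of Garrett's kernel \cite{Ga,PSR}. For $r=1$ over $\Q$, this comparison goes back to Gross and Keating \cite{GKe}.

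Following Yun--Zhang \cite{YZ} and Feng--Yun--Zhang \cite{FYZ1,FYZ2}, we write the contribution of a form $T$ as $\Tr(H^r\circ\Fr)$. Here $H$ is a correspondence acting on the homology of a variety $\cM_T$ of self-dual lattices. Shnidman \cite{Sh} identified the corresponding operator for toric periods with $\mathbf e+\mathbf f\in\mathfrak{sl}_2$, and diagonalized it by conjugation. We use that device here. Our $\cM_T$ can have large dimension, but we show that its homology in each degree is isomorphic, compatibly with $H$, to the $H_0$ of a smaller variety of the same type, one place at a time.

The diagonal is not proper, and singular forms are hard to handle on both sides. As in \cite{YZZ}, we avoid these problems by choosing the test function well. With no level structure to work with, we do so by inserting Hecke operators at inert places and at one place of very large degree.

\subsection{Outline}
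Section \ref{s:analytic} expresses an analytic distribution in terms of $\sL(\Pi,s)$, and then as a sum over quadratic forms. Section \ref{s:geometric} does the same for the intersection numbers. Section \ref{s:comparison} computes the traces, matches the two sums term by term, and constructs the test function.

\subsection{Notation}
Put $\gamma=g-1$. We write $\omega$ for the canonical bundle of $X$ and $\zeta$ for its zeta function. A place $x$ has uniformizer $\varpi$ and residue field of order $q_x$. Sums over groupoids are weighted by $1/|\Aut|$. We fix a nontrivial character $\psi$ of $k$, a prime $\ell\nmid q$, and an isomorphism $\Ql\simeq\C$. Homology and cohomology are taken over $\bar k$ with coefficients in $\Ql$, and Tate twists are omitted.

\section{Analytic distribution}\label{s:analytic}

\subsection{Automorphic forms}
The algebra $\sH$ has a basis $h_D$ indexed by effective divisors. It acts on all functions $\phi$ on $\Bun_G(k)$: the value $(h_D\phi)(\cE)$ is the sum of $\phi(\cE')$ over subsheaves $\cE'\subset\cE$ with $\det\cE'=(\det\cE)(-D)$. If $D$ and $D'$ are disjoint, then $h_Dh_{D'}=h_{D+D'}$. For a finite set of places $\Sigma$, let $\sH^\Sigma$ be the span of the $h_D$ with $D$ disjoint from $\Sigma$. For $\bD=(D_1,D_2,D_3)$, put $h_\bD=\bigotimes h_{D_i}$.

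A class $\tau\in H^1(X,\omega(-D))$ defines an extension $\cW_\tau$ of $\cO$ by $\omega(-D)$, and it pairs with $1\in H^0(X,\cO(D))$. Set
\[
c_D(\phi)=q^{\deg D}\operatorname*{avg}_\tau\ \phi(\cW_\tau)\psi(\langle1,\tau\rangle).
\]
The usual upper triangular coset representatives for $h_D$ give
\begin{equation}\label{cD}
c_D(\phi)=c_0(h_D\phi).
\end{equation}
The Hecke operators are self-adjoint for the bilinear pairing $\langle\phi,\phi'\rangle=\sum\phi\phi'$. For an unramified cuspidal $\pi$, let $\phi_\pi$ be the spherical vector with $c_0(\phi_\pi)=1$. The Rankin--Selberg method gives (cf.\ \cite[\S4]{YZ})
\begin{equation}\label{norm}
\langle\phi_\pi,\phi_\pi\rangle=2q^{2\gamma}L(\pi,\Ad,1).
\end{equation}

\subsection{Definition of the distribution}
Let $\cW$ be a rank $6$ bundle with a symplectic form valued in a line bundle $\cS$. For $\mathrm{Re}(s)\gg0$, the normalized Siegel Eisenstein series is
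\[
E(\cW,s)=q^{6\gamma s}\zeta(2s+2)\zeta(4s+2)\sum_{\mathcal P}q^{(2s+2)(\deg\mathcal P-\frac12\deg\cW)},
\]
where $\mathcal P$ runs over the Lagrangian subbundles.

Let $G'$ be the group of triples in $\GL_2^3$ with a common determinant $\nu$, modulo scalars. A point of $\Bun_{G'}(k)$ is a triple of rank $2$ bundles with a common determinant $\cS$, up to simultaneous twist. Their direct sum is symplectic, so $E$ restricts to $\Bun_{G'}(k)$. Let $\Phi_s$ be the sum of this restriction along the finite fibers of $\Bun_{G'}(k)\to\Bun_G(k)^3$. For $f\in\sH^{\otimes3}$, define
\[
\J(f,s)=c_0^{\otimes3}(f\Phi_s).
\]

\subsection{Spectral decomposition}
The next result is the integral representation of Garrett and of Piatetski-Shapiro and Rallis \cite{Ga,PSR}. We include a proof, to fix the constant and to show that the characteristic plays no role.

\begin{proposition}\label{garrett}
$\langle\Phi_s,\phi_{\pi_1}\otimes\phi_{\pi_2}\otimes\phi_{\pi_3}\rangle=\sL(\Pi,s+1/2)$.
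\end{proposition}

\begin{proof}
Let $W_i$ be the symplectic plane over $F$ with basis $v_i,w_i$. We unfold along the $G'(F)$-orbits of Lagrangians $P\subset W_1\oplus W_2\oplus W_3$. If $P$ meets some $W_i$ in a line, then the unipotent group fixing that line acts trivially on $P$. Such an orbit contributes zero, by cuspidality.

Otherwise each $P\cap W_i^\perp$ is a line. These three lines are mutually orthogonal, so their nonzero components in each $W_i$ are proportional. It follows that $P$ is in the orbit of
\[
P_0=\langle v_1-v_2,\ v_2-v_3,\ w_1+w_2+w_3\rangle.
\]
The stabilizer of $P_0$ is generated by the elements $t(a)=\mathrm{diag}(a,1)$, placed in all three factors, and the group $N_0$ of upper unipotent triples $n(b_1,b_2,b_3)$ with $\sum b_i=0$.

Let $\mathfrak p$ be the wedge of the given basis of $P_0$, and put $\Ht(h)=|\nu(h)|^{3/2}\|h^{-1}\mathfrak p\|$. Give integral points volume $1$, so that $N_0(F)\backslash N_0(\A)$ has volume $q^{2\gamma}$. Expanding the cusp forms along $N_0$, we find that the pairing equals
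\[
q^{6\gamma s+2\gamma}\zeta(2s+2)\zeta(4s+2)\int_{N_0(\A)\backslash G'(\A)}W(h)\Ht(h)^{-2s-2}\,dh,
\]
where $W$ is the product of the three Whittaker functions. There is an idele $a$ with $|a|=q^{2\gamma}$ such that $W(t(a)h)$ is a product of normalized spherical Whittaker functions, for additive characters $\psi_x$ of conductor $\cO_x$. Replacing $h$ by $t(a)h$ produces the factor $|a|^{s+1}|a|^{-2}$. The pairing is therefore
\[
q^{8\gamma s}\zeta(2s+2)\zeta(4s+2)\prod_xZ_x,
\]
where $Z_x$ is the unramified local integral.

To compute $Z_x$, take $h=n(b,0,0)t$ with $t$ diagonal. Modulo units, $t$ is determined by the valuations $n_1,n_2,n_3$ of its three simple roots, which are any integers of equal parity. The Whittaker function vanishes unless all $n_i\geq0$. Put $n=\sum n_i$ and $m=\min n_i$, and let $\chi_{n_i}$ be the character of $\Sym^{n_i}$ at the Satake parameter of $\pi_{i,x}$. Then
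\[
W_x(h)=\psi_x(b)q_x^{-n/2}\chi_{n_1}\chi_{n_2}\chi_{n_3},\qquad
\Ht_x(h)=q_x^{n/2}\max(|b|,q_x^{-m}),
\]
and the Iwasawa measure contributes $q_x^n$. We have
\[
\int\psi_x(b)\max(|b|,q_x^{-m})^{-\sigma}\,db=(1-q_x^{-\sigma})\sum_{j=0}^mq_x^{j(\sigma-1)}.
\]
With $u=q_x^{-s-1/2}$, this gives
\[
Z_x=(1-q_x^{-2s-2})\sum_{n_1,n_2,n_3}\chi_{n_1}\chi_{n_2}\chi_{n_3}\sum_{j=0}^mu^{n-2j}.
\]

Now use the classical description of the covariants of a binary trilinear form \cite{LP}. They are generated by the form itself (degree $1$, weight $(1,1,1)$), three Hessians (degree $2$, weights the permutations of $(2,0,0)$), a Jacobian (degree $3$, weight $(1,1,1)$), and an invariant of degree $4$. The only relation expresses the square of the Jacobian in terms of the others. So the graded multiplicity of the highest weight $(n_1,n_2,n_3)$ in $\Sym^\bullet(\C^2\otimes\C^2\otimes\C^2)$ is $(1-u^4)^{-1}\sum_{j=0}^mu^{n-2j}$. Hence
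\[
Z_x=(1-q_x^{-2s-2})(1-q_x^{-4s-2})L_x(\Pi,s+1/2).\qedhere
\]
\end{proof}

\subsection{Geometric expression}\label{ss:forms}
A \emph{form} $T=(\cF,\cN,Q)$ is a vector bundle $\cF$ on $X$ with a quadratic form $Q$ valued in a line bundle $\cN$. It is \emph{nonsingular} if $Q$ is generically nondegenerate, and \emph{primitive} if $Q$ is nonzero on every fiber.

Let $\cT(\bD)$ be the finite groupoid of tuples $(\cL_2,\cL_3,\cN,Q)$, where $Q$ is an $\cN$-valued quadratic form on $\cF=\cO\oplus\cL_2\oplus\cL_3$ whose restriction to the $i$-th summand has divisor $D_i$. Define the groupoid $\cT(D_2,D_3)$ of binary forms in the same way.

Let $T$ be a nonsingular primitive ternary form. At a place $x$ it can be diagonalized as $\langle u_0,u_1\varpi^b,u_2\varpi^c\rangle$, with units $u_i$ and $0\leq b\leq c$. Put $n=b+c$. Let $\epsilon=1$ if this form is isotropic over $F_x$, and $\epsilon=-1$ otherwise. If $b$ is even, let $\xi$ be the quadratic residue symbol of $-u_0u_1$. Define
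\begin{equation}\label{Px}
P_x(z)=\sum_{0\leq2i<b}q_x^i\left(z^{n-4i}+\epsilon z^{4i-n}\right)+q_x^{b/2}\sum_{j=0}^{c-b}\xi^jz^{c-b-2j},
\end{equation}
where the second sum is omitted when $b$ is odd. Set $P_T(z)=\prod_xP_x(z^{\deg x})$.

The Siegel series of $T$ at $x$ is
\[
\beta_x(\sigma)=\sum_{R\in\Sym_3(F_x)/\Sym_3(\cO_x)}\psi_x(\mathrm{tr}\,QR)\,q_x^{-\sigma l(R)},
\]
where $l(R)$ is the length of $(R\cO_x^3+\cO_x^3)/\cO_x^3$. Over $\Q_p$, the next lemma is a case of Katsurada's formula \cite{Ka}.

\begin{lemma}\label{siegel}
Write $P_x(z)=z^nG(z^{-2})$. Then
\[
\beta_x(\sigma)=(1-q_x^{-\sigma})(1-q_x^{2-2\sigma})\,G(q_x^{2-\sigma}).
\]
\end{lemma}

\begin{proof}
In this proof, write $q$ for $q_x$ and put $t=q^{2-\sigma}$. Let $T_x=\langle u_0\rangle\perp L$. For an integral lattice $M\supset L$, let $G_M(t)$ be the polynomial $G$ attached to $\langle u_0\rangle\perp M$. Put $G_M=0$ if $M$ is not integral.

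It suffices to treat large integers $\sigma$. Then $\beta_x(\sigma)$ is the density of representations of $T_x$ by $\sigma$ hyperbolic planes. Sort these by the saturation of their image, and count primitive representations modulo $\varpi$ by Witt's theorem, as in \cite[\S5.6]{Ki}. The result is
\[
\beta_x(\sigma)=(1-q^{-\sigma})(1-q^{2-2\sigma})\sum_{M\supset L\text{ integral}}t^{2\,\mathrm{length}(M/L)}\mu_M,
\]
where $\mu_M$ is $1$, $1+\xi t$ or $1-t^2$ according as the form on $M/\varpi M$ has rank $2$, $1$ or $0$. By M\"obius inversion, we must show that
\[
\partial_M:=G_M-t^2\sum_{M'}G_{M'}+qt^4G_{\varpi^{-1}M}
\]
equals $\mu_M$ for all integral $M$. Here $M'$ runs over the $q+1$ overlattices of index $q$.

Suppose $M$ has type $(b,c)$. If $b<c$, then $q$ of the $M'$ have type $(b-2,c)$ and the same $\xi$, and the last has exponents $b$ and $c-2$. If $b=c$, the $M'$ correspond to lines in $M/\varpi M$, with the form $\varpi^{-b}Q$. Isotropic lines give type $(b-1,b-1)$. The others give type $(b-2,b)$, and for even $b$ the two signs $\xi$ occur equally often. The sign $\epsilon$ never changes, and $\epsilon=\xi^c$ when $b$ is even. From (\ref{Px}),
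\[
G_M=\sum_{j=0}^c(\xi t)^j\quad(b=0),\qquad G_M=1+\epsilon t^n+qt^2G_{\varpi^{-1}M}\quad(b\geq1).
\]
The case $b=0$ follows at once. The list of types gives
\[
\sum_{M'}G_{M'}=\begin{cases}1+\epsilon t^{n-2}&\text{if }b=1,\\1+\epsilon t^{n-2}+q(1+t^2)G_{\varpi^{-1}M}&\text{if }b=2,\end{cases}
\]
where for $b=c=1$ we use that there are $1+\epsilon$ isotropic lines. So $\partial_M=1-t^2$ in both cases. If $b\geq3$, apply the recursion for $G$ to every term of $\partial_M$. This gives $\partial_M=(1-t^2)(1-qt^2)+qt^2\partial_{\varpi^{-1}M}$, which is $1-t^2$ by induction.
\end{proof}

\begin{proposition}\label{Jsum}
If every $T\in\cT(\bD)$ is nonsingular and primitive, then
\[
\J(h_\bD,s)=\sum_{T\in\cT(\bD)}P_T(q^s).
\]
\end{proposition}

\begin{proof}
Put $\cS=\cN\otimes\omega^{-1}$ and $N=\sum\deg D_i$. A class $\tau\in H^1(X,\Sym^2\cF\otimes\cS^{-1})$ defines a symplectic extension $\cW_\tau$ of $\cF^\vee\otimes\cS$ by $\cF$. Let $E_T$ be the average over $\tau$ of $E(\cW_\tau,s)\psi(\langle Q,\tau\rangle)$.

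Over the bundles occurring in $\bigotimes c_{D_i}$, the fiber of $\Bun_{G'}(k)\to\Bun_G(k)^3$ is the groupoid of diagonal forms in $\cT(\bD)$. Restricting $E$ to diagonal classes $\tau$ sums its Fourier coefficients over the off-diagonal entries of $Q$. So (\ref{cD}) gives $\J(h_\bD,s)=q^N\sum_TE_T$.

Since $T$ is nonsingular, only Lagrangians generically transverse to $\cF$ contribute to $E_T$. Put $m=\deg\cF-\frac32\deg\cS=3\gamma-N/2$. Such a Lagrangian is a rational splitting of $\cW_\tau$. If its polar part is $(R_x)$, then $\deg\mathcal P-\frac12\deg\cW_\tau=-m-\sum l(R_x)\deg x$. Each polar part determines $\tau$, and the splittings with that polar part form a torsor under $H^0(X,\Sym^2\cF\otimes\cS^{-1})$. The Euler characteristic of $\Sym^2\cF\otimes\cS^{-1}$ is $4m-6\gamma$. By Lemma \ref{siegel},
\[
E_T=q^{6\gamma s+4m-6\gamma-(2s+2)m}\zeta(2s+2)\zeta(4s+2)\prod_x\beta_x(2s+2)=q^{-N}P_T(q^s).\qedhere
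\]
\end{proof}

\section{Geometric distribution}\label{s:geometric}

\subsection{Diagonal cycles}\label{ss:cycles}
The Hecke correspondence $Z_D\to S^{[2]}$ classifies maps $\varphi\colon\cE\to\cE'$ of rank $2$ shtukas with $\mathrm{div}(\det\varphi)=D$, modulo simultaneous twisting. By \cite[\S5.3]{YZ}, it is proper over each factor $S$, and its fibers over $X^r$ have dimension $r$. The cycles $[Z_D]$ compose like the $h_D$. These relations are identities of $2r$-cycles over $X^r$, since they can be checked over the generic point. So $\sH$ acts on
\[
\cK=Rp_!\Ql,\qquad p\colon S\to X^r,
\]
which is the colimit of the corresponding complexes for open substacks of finite type. The K\"unneth formula gives $H_c^*(S^{[n]})=H^*(X^r,\cK^{\otimes n})$.

Let $B\colon\cK\otimes\cK\to\Ql[-2r]$ be the fiberwise intersection pairing. Passing from $\varphi$ to its adjugate shows that $Z_D$ is symmetric. Hence $\sH$ is self-adjoint for $B$.

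We use the following results on $M=H_c^*(S_{\bar\eta})$, where $\bar\eta$ is a geometric generic point of $X^r$.
\begin{enumerate}[(a)]
\item The cohomology sheaves of $\cK$ are ind-lisse \cite{X3}.
\item For any place $x$, $M$ is finitely generated over $\C[h_x]$ \cite{X2}.
\item The constant term map on $M$ is compatible with the Satake transform, and its kernel $M^{\mathrm{cusp}}$ is finite dimensional \cite{X1}.
\item $M^{\mathrm{cusp}}$ is a direct sum of subspaces $M_\rho$ indexed by semisimple Galois representations $\rho$ with values in $\mathrm{SL}_2$. The only eigenvalue of $h_x$ on $M_\rho$ is $q_x^{1/2}\Tr\rho(\Fr_x)$. If $\rho$ is the irreducible parameter of an unramified cuspidal $\pi$, then $M_\rho\simeq\C\phi_\pi\otimes\rho^{\boxtimes r}$ as a module for $\sH$ and $\pi_1(X)^r$ \cite[\S1 and Cor.\ 3.1]{LZ}.
\end{enumerate}

\begin{proposition}\label{isotypic}
Let $\pi$ be unramified and cuspidal. There is an $\sH$-stable decomposition $\cK=\cV_\pi[-r]\oplus\cK'$ with the following properties.
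\begin{enumerate}[$(1)$]
\item $\cV_\pi$ is a local system on which $\sH$ acts by $\lambda_\pi$.
\item For each finite set $\Sigma$, some element of $\sH^\Sigma$ acts as the projection onto $\cV_\pi[-r]$.
\item $B$ is perfect on $\cV_\pi$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $R^\Sigma\subset R$ be the images of $\sH^\Sigma\subset\sH$ in $\mathrm{End}(M)$. By (b), this is a finite extension of noetherian rings. By (c), $\sH$ acts on $M/M^{\mathrm{cusp}}$ through its Satake transform to $\C[\Pic(X)]$. Thus $\mathrm{Spec}\,R$ is the union of a closed set of Eisenstein characters and finitely many characters described by (d).

The character $\lambda_\pi$ is not Eisenstein, so it is an isolated point. By Chebotarev's theorem, no other point has the same image in $\mathrm{Spec}\,R^\Sigma$. Its idempotent therefore lies in $R^\Sigma$. Lift it to $e\in\sH^\Sigma$. By (a), $e^2-e$ kills the cohomology sheaves of the bounded complex $\cK$, so it is nilpotent on $\cK$. After replacing $e$ by a polynomial in $e$, it is idempotent on $\cK$. Commuting idempotents which agree on cohomology are equal, so the resulting summand does not depend on $\Sigma$. By (d), the generic stalk of its cohomology is the irreducible representation $\rho^{\boxtimes r}$. In particular, that cohomology lies in a single degree.

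The partial Frobenius maps are universal homeomorphisms, so they preserve the intersection pairing up to scalars. The radical of the pairing on $\rho^{\boxtimes r}$ is therefore stable under $\pi_1(X)^r$. It remains to find one class of degree $r$ in our summand with nonzero self-intersection.

Consider a fiber of $S$ with legs $(y_1,y_1,\ldots,y_{r/2},y_{r/2})$, where the $y_j$ are distinct. It contains the locus where each second modification undoes the one before it. This locus is a disjoint union of stacks $[(\mathbb P^1)^{r/2}/\Aut\,\cE]$, indexed by $\cE\in\Bun_G(k)$. The normal bundle is the sum of the bundles $\cO(-2)$ on the factors. Taking cycle classes commutes with the Hecke operators away from the $y_j$. So the cycle with coefficients $\phi_\pi(\cE)$ lies in our summand, and its self-intersection is $(-2)^{r/2}\langle\phi_\pi,\phi_\pi\rangle\neq0$.
\end{proof}

Put $\cV=\cV_{\pi_1}\otimes\cV_{\pi_2}\otimes\cV_{\pi_3}$. The proposition gives $H_c^{4r}(S^{[3]})_\Pi=H^r(X^r,\cV)$. The intersection pairing on this space is perfect, by Poincar\'e duality on $X^r$. This justifies the definition of $[\Delta^r]_\Pi$.

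Call $e\in\sH$ a \emph{projector for $\pi$} if it acts as the projection in Proposition \ref{isotypic}, both for our $r$ and for $r=0$. Taking a product shows that each $\sH^\Sigma$ contains one.

\subsection{Geometric distribution}
We use derived stacks as in \cite{FYZ2}, and virtual classes of quasi-smooth stacks as in \cite{Kh}. All fiber products in this section are derived.

A pair $(\cE,\cE')$ of rank $2$ bundles gives the bundle $V=\mathcal Hom(\cE,\cE')$. The determinant is a perfect quadratic form on $V$, valued in $\cN=\det\cE'\otimes\det\cE^{-1}$. This identifies $\Bun_2^2/\Pic_X$ with the stack of $\mathrm{GSO}_4$-bundles. A pair of elementary modifications at the same point $y$ corresponds to an isotropic line $l\subset V_y$. If $V'$ is the modified bundle, then $V\cap V'$ is the sheaf $V^l$ of sections whose value at $y$ is orthogonal to $l$.

Let $\cM_n$ be the derived stack of triples $(V,\cF,\varphi)$, with $\cF$ of rank $n$ and $\varphi\in R\mathrm{Hom}(\cF,V)$. Let $C_n$ be the derived stack of tuples $(V,y,l,\cF,\varphi)$ with $\varphi\in R\mathrm{Hom}(\cF,V^l)$. The inclusions of $V^l$ in $V$ and $V'$ define a symmetric correspondence
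\[
p_0,p_1\colon C_n\to\cM_n.
\]
It lies over the derived stack $A_n$ of forms of rank $n$, through $\varphi\mapsto\det\circ\varphi$. The pairs $(y,l)$ form a smooth projective threefold over $\cM_n$, and $C_n$ is the derived zero locus in it of the section
\begin{equation}\label{section}
\varphi_y\colon\cF_y\to V_y/l^\perp
\end{equation}
of a rank $n$ bundle. So $p_0$ is proper and quasi-smooth, of virtual relative dimension $3-n$.

Let $C_n^r$ be the $r$-fold composite of $C_n$. Its fiber product with the graph of Frobenius in $\cM_n\times\cM_n$ maps to the discrete groupoid $A_n(k)$. Let $\Sht(T)$ be the fiber over $T$. Frobenius has zero differential, so $\Sht(T)$ is quasi-smooth of virtual dimension $(3-n)r$. We also write $\cM_T$ for the classical fiber of $\cM_n$ over $T$.

For $T=(\cO,\cO(D),1)$, the classical truncation of $\Sht(T)$ is $Z_D$. It has the expected dimension $2r$, so $\Sht(T)=Z_D$ and the virtual class is $[Z_D]$. Now $R\mathrm{Hom}(-,V)$ takes direct sums to products, and fiber products commute with one another. Moreover, two lifts of a point of $S^{[2]}$ to a $\mathrm{GSO}_4$-shtuka differ by twisting $\cE$ by an object of $\Pic_X(k)$. We obtain an isomorphism of derived stacks
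\begin{equation}\label{decomp}
Z_{D_1}\times_{S^{[2]}}Z_{D_2}\times_{S^{[2]}}Z_{D_3}=\coprod_{T\in\cT(\bD)}[\Sht(T)/\Aut\,T],
\end{equation}
where $\Aut\,T$ is taken in $\cT(\bD)$. The same holds for two factors.

\begin{definition}\label{admissible}
A triple $\bD$ is \emph{admissible} if
\begin{enumerate}[(i)]
\item no place lies in all three $D_i$;
\item every $T\in\cT(\bD)$ is nonsingular;
\item every $T'\in\cT(D_2,D_3)$ is anisotropic over $\bar k(X)$.
\end{enumerate}
An element of $\sH^{\otimes3}$ is admissible if it is a linear combination of $h_\bD$ with $\bD$ admissible.
\end{definition}

Condition (i) implies that every $T\in\cT(\bD)$ is primitive.

\begin{lemma}\label{proper}
If $\bD$ is admissible, then $Z_{D_2}\times_{S^{[2]}}Z_{D_3}$ is proper over $k$.
\end{lemma}

\begin{proof}
It suffices to show that $\cM_{T'}$ is proper for each $T'\in\cT(D_2,D_3)$, since $\Sht(T')$ is then a fiber product of proper stacks. A point of $\cM_{T'}$ gives two maps $\varphi_2,\varphi_3$. Composing $\varphi_3$ with the adjugate of $\varphi_2$ gives a twisted endomorphism of $\cE$, whose characteristic polynomial depends only on $T'$. By (iii), the spectral curve is geometrically integral.

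Such Higgs bundles are the torsion-free sheaves of rank $1$ on that curve \cite{BNR}. Modulo $\Pic_X$, they form the quotient of two projective pieces of the compactified Picard scheme \cite{AK} by the Jacobian of $X$. This is a proper stack. Finally, $\cM_{T'}$ is projective over it, because $\cE'$ is a subsheaf of $\cE\otimes\cN$ of fixed colength subject to closed conditions.
\end{proof}

For admissible $\bD$, the stack (\ref{decomp}) is therefore proper. We define
\[
\I_r(h_\bD)=\deg\left([Z_{D_1}]\cdot[Z_{D_2}]\cdot[Z_{D_3}]\right),
\]
using the refined intersection product on the smooth stack $S^{[2]}$, and extend $\I_r$ linearly to admissible elements.

\begin{proposition}\label{Ispectral}
Let $f=f_1\otimes f_2\otimes f_3$ be admissible, and suppose that each $f_i$ is divisible by a projector for $\pi_i$. Then
\[
\I_r(f)=\lambda_\Pi(f)\left\langle[\Delta^r]_\Pi,[\Delta^r]_\Pi\right\rangle.
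\]
\end{proposition}

\begin{proof}
Let $z_i\in H^{2r}(S^{[2]})$ be the class of the Hecke correspondence attached to $f_i$. Let
\[
\theta_i\in H^0(X^r,\cV_{\pi_i}\otimes\cV_{\pi_i})\subset H_c^{2r}(S^{[2]})
\]
be the tensor inverse to $B$. As a functional on $H_c^{4r}(S^{[2]})$, the class $z_i$ is induced by $B\circ(f_i\otimes1)$. By self-adjointness, this is $\lambda_{\pi_i}(f_i)$ times the map which projects both factors to $\cV_{\pi_i}$ and then applies $B$. Pairing with $\theta_i$ induces that same map. By Poincar\'e duality, $z_i$ is the image of $\lambda_{\pi_i}(f_i)\theta_i$ in ordinary cohomology.

By Lemma \ref{proper}, the refined product of the second and third correspondences gives a class $w\in H_c^{4r}(S^{[2]})$ lifting $z_2z_3$. A product of classes has compact support as soon as one factor does. Hence
\[
\I_r(f)=\int z_1w=\lambda_{\pi_1}(f_1)\int\theta_1w=\lambda_{\pi_1}(f_1)\int\theta_1z_2z_3=\lambda_\Pi(f)\int\theta_1\theta_2\theta_3.
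\]

The triple cup product and integration along the fibers of $p$ define a map $\cV[-3r]\to\Ql[-2r]$, that is, a class $\delta\in H^r(X^r,\cV^\vee)$. Under the self-duality of $\cV$, this class is $[\Delta^r]_\Pi$. By the K\"unneth formula, integrating $\theta_1\theta_2\theta_3$ along the fibers of $S^{[2]}\to X^r$ gives the contraction of $\delta\cup\delta$ with $\theta_1\otimes\theta_2\otimes\theta_3$. No signs appear, as $r$ is even. The integral of this contraction over $X^r$ is the self-intersection of $[\Delta^r]_\Pi$.
\end{proof}

\subsection{Intersections as traces}\label{ss:traces}
Let $A\subset A_3$ be the locus of nonsingular forms, and let $\cM\subset\cM_3$ be its preimage. For a point $(\cF,\cN,Q)$ of $A$, put
\[
\cF^+=\cF\perp(\det\cF\otimes\cN^{-1}),
\]
where the form on the second summand is the discriminant of $Q$.

\begin{lemma}\label{smooth}
The stacks $\cM$ and $A$ are smooth. The map $\cM\to A$ is representable and projective. It classifies self-dual lattices $V$ containing $\cF^+$.
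\end{lemma}

\begin{proof}
The obstruction space for $\cM$ is $H^1$ of the cokernel of
\[
\mathfrak{gl}(\cF)\oplus\mathfrak{gso}(V)\to\mathcal Hom(\cF,V).
\]
By Witt's theorem this map is surjective wherever $Q$ is nondegenerate. So the cokernel is torsion, and the obstruction space vanishes. The same argument applies to $A$.

Given the orientation of $V$, the cross product extends $\varphi$ to an isometric embedding of $\cF^+$. Conversely, an isometric embedding of $\cF^+$ arises in this way from a unique orientation. Self-dual lattices between $\cF^+$ and its dual form a closed subscheme of a relative Quot scheme.
\end{proof}

Fix $T\in A(k)$. The localized Euler class of (\ref{section}) defines a Gysin map $p_0^!$, and hence a degree preserving operator
\[
H=p_{1*}p_0^!\colon H_*(\cM_T)\to H_*(\cM_T).
\]
It commutes with pushforward $\Fr$ along the Frobenius endomorphism.

\begin{proposition}\label{Isum}
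If $\bD$ is admissible, then
\[
\I_r(h_\bD)=\sum_{T\in\cT(\bD)}\Tr\left(H^r\circ\Fr;\,H_*(\cM_T)\right),
\]
where $\Tr$ is the alternating sum of the traces.
\end{proposition}

\begin{proof}
The refined product is the virtual class of (\ref{decomp}), so we must compute the degree of the virtual class of $\Sht(T)$. Choose a smooth map $U\to A$ from a scheme of finite type, with a point $u\in U(k)$ above $T$. By Lemma \ref{smooth}, the base change $\cM_U$ is a smooth scheme, projective over $U$. The virtual class $[C^r_{3,U}]$ is a self-correspondence of $\cM_U$ over $U$, of dimension $\dim\cM_U$. The virtual class of $\Sht(T)$ is the part above $u$ of its refined intersection with the graph of Frobenius.

By the Lefschetz formula \cite[Prop.\ A.12]{YZ}, the degree of such an intersection is the trace of the correspondence composed with Frobenius on the cohomology of the fiber $\cM_T$. Localized Euler classes commute with base change and composition, and $C_3$ is symmetric. So the correspondence acts on that cohomology by the transpose of $H^r$.
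\end{proof}

\section{Comparison of traces}\label{s:comparison}

\subsection{Representations}
Give $\Sym^n\C^2$ the basis $v_j=\mathsf x^j\mathsf y^{n-j}$. The element $\mathbf e+\mathbf f=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ of $\mathfrak{sl}_2$ acts by
\begin{equation}\label{ef}
v_j\mapsto(n-j)v_{j+1}+jv_{j-1}.
\end{equation}
The same matrix, viewed in $\GL_2$, acts by the reversal $\iota\colon v_j\mapsto v_{n-j}$.

\begin{lemma}\label{sl2}
For $a\in\{0,1\}$, we have
\[
\Tr\left(z^{\mathbf e+\mathbf f}\iota^a;\,\Sym^n\C^2\right)=\sum_{j=0}^n(-1)^{aj}z^{n-2j}.
\]
\end{lemma}

\begin{proof}
As in \cite[\S4.1]{Sh}, conjugate the matrix to $\mathrm{diag}(1,-1)$. On the vector $(\mathsf x+\mathsf y)^{n-j}(\mathsf x-\mathsf y)^j$, the two operators have eigenvalues $n-2j$ and $(-1)^j$.
\end{proof}

\subsection{Local factors}
Let $T$ be a nonsingular primitive ternary form, and let $\bar x\in X(\bar k)$ lie above a place $x$. Choose a local section of $\cF$ on which $Q$ generates $\cN$. Then $\cF^+\otimes F_x$ is a quaternion algebra with its norm form, and the chosen section is its unit. This algebra is split if and only if $\epsilon=1$. The orthogonal complement of the unit in $\cF$ is a rank $2$ lattice $L$ of traceless elements. It has an orthogonal basis $\alpha,\beta$ with norms of valuations $b$ and $c$.

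The quaternion algebra splits over $\bar k(X)$, so we view $\alpha$ and $\beta$ as anticommuting $2\times2$ matrices. The self-dual lattices containing the unit are the orders $\mathrm{End}(\Lambda)$. Let $\Gr$ be the affine Grassmannian of $\PGL_2$ at $\bar x$, and let $\cM(L)\subset\Gr$ be the variety of classes of lattices $\Lambda$ stable under $L$. By Lemma \ref{smooth}, up to nilpotents,
\[
\cM_T\otimes\bar k=\prod_{\bar x}\cM(L_{\bar x}).
\]

The section (\ref{section}) can vanish only when $y$ is a zero of the discriminant of $Q$. Near $y=\bar x$, it depends only on the factor $\cM(L_{\bar x})$, and the modification changes only that factor. So
\begin{equation}\label{kunneth}
H=\sum_{\bar x}H_{\bar x}\qquad\text{on}\qquad H_*(\cM_T)=\bigotimes_{\bar x}H_*(\cM(L_{\bar x})).
\end{equation}
An isotropic line in $\mathrm{End}(\Lambda_y)$ is a pair of lines in $\Lambda_y$. The equation coming from the unit cuts out the diagonal transversally. Thus $H_{\bar x}$ is obtained as follows. Pull back to the space of triples $(\Lambda,y,\langle w\rangle)$, where $y$ is near $\bar x$ and $\langle w\rangle\subset\Lambda_y$ is a line. Intersect with the localized Euler class of
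\begin{equation}\label{localsection}
(w\wedge\alpha w,\ w\wedge\beta w).
\end{equation}
Then push forward to the modified lattice. This recipe also applies to $\varpi^{-i}L$, for $0\leq2i\leq b$.

The $\bar k$-points of $\Gr$ are the vertices of a tree, and its two connected components are the two parities of vertices. For a vertex $v$, let $\Gr_i(v)$ be the Schubert variety of vertices whose distance from $v$ is at most $i$ and has the parity of $i$. It has one cell in each dimension $0,\ldots,i$. In degrees at most $2i$, its homology agrees with that of the component of $\Gr$ containing it.

\begin{lemma}\label{homology}
The homology of $\cM(L)$ lies in degrees $2i$ with $0\leq2i\leq b$. For these $i$, the rule $[v]\mapsto[\Gr_i(v)]$ defines an isomorphism
\[
\kappa_i\colon H_0(\cM(\varpi^{-i}L))\to H_{2i}(\cM(L)).
\]
If $b=0$, then $\cM(L)$ is a path with $c+1$ vertices. If $b>0$, it has two connected components, one of each parity.
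\end{lemma}

\begin{proof}
Suppose $b=0$. Over the completed local ring we may take $\alpha=\mathrm{diag}(1,-1)$, and then $\beta$ is antidiagonal. The vertices stable under $\alpha$ form an apartment. Those also stable under $\beta$ form a path $v_0,\ldots,v_c$, where in a basis of the $j$-th lattice
\begin{equation}\label{beta}
\beta=\begin{pmatrix}0&\varpi^j\\\varpi^{c-j}&0\end{pmatrix}.
\end{equation}
If $b=1$, then $\alpha$ is a uniformizer of a ramified quadratic extension, and $\beta$ is conjugation followed by multiplication by an integer. The stable lattices are the fractional ideals. They form a path with two vertices.

In general, put $j=\lfloor b/2\rfloor$. For traceless $\alpha'$ with integral square, the vertices stable under $\alpha'$ form a subtree. Those stable under $\varpi\alpha'$ form its neighborhood of radius $1$, as one sees by passing from $\Lambda$ to $\Lambda+\alpha'\Lambda$. For two subtrees that meet, taking neighborhoods commutes with intersection. So $\cM(L)$ is the neighborhood of radius $j$ of the path $\cM(\varpi^{-j}L)=\{v_0,v_1,\ldots\}$.

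Assume $j\geq1$. If the path is one vertex, then $\cM(L)=\Gr_j(v_0)\sqcup\Gr_{j-1}(v_0)$. Otherwise $\cM(L)=\bigcup_m\Gr_j(v_m)$, and for $m\geq2$ the variety $\Gr_j(v_m)$ meets the union of the earlier ones in $\Gr_{j-1}(v_{m-1})$. By Mayer--Vietoris, the classes $[\Gr_j(v_m)]$ form a basis of $H_{2j}(\cM(L))$, and in lower degrees $\cM(L)$ has the homology of $\Gr$. Finally, $H_{2i}(\Gr)$ has a basis consisting of one class $[\Gr_i(v)]$ for each parity of $v$. This proves all the claims.
\end{proof}

\begin{lemma}\label{commute}
$H_{\bar x}\circ\kappa_i=\kappa_i\circ H_{\bar x}$.
\end{lemma}

\begin{proof}
We may assume $i\geq1$. Let $v=[\Lambda]\in\cM(\varpi^{-i}L)$, and put $\alpha'=\varpi^{-i}\alpha$ and $\beta'=\varpi^{-i}\beta$. Let $Y_0$ be the surface of pairs $(y,\langle w\rangle\subset\Lambda_y)$. Represent the localized Euler class of $(w\wedge\alpha'w,w\wedge\beta'w)$ by a zero-cycle $\sum m_\mu[l_\mu]$ in the fiber above $\bar x$. If $v_\mu$ is the neighbor of $v$ in the direction $l_\mu$, then $H_{\bar x}[v]=\sum m_\mu[v_\mu]$.

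The class $H_{\bar x}[\Gr_i(v)]$ is supported on $\Gr_{i+1}(v)$. Since $\dim\Gr_{i-1}(v)<i$, we may compute it away from $\Gr_{i-1}(v)$. So we only need triples $(\Lambda_1,y,\langle w\rangle)$ near those with $y=\bar x$ whose modified lattice is at distance $i+1$ from $v$.

These triples are parametrized by the space $Y_i$ of pairs $(y,w)$, where $w$ is a section of $\mathbb P(\Lambda)$ over the divisor $i\bar x+y$. The lattice is $\Lambda_1=\cO w+\varpi^i\Lambda$, and the line in $\Lambda_{1,y}$ is spanned by $w$. Evaluation at $y$ gives a map $Y_i\to Y_0$. It is smooth, as one sees in the coordinates $w=(1,w_0+w_1\varpi+\cdots+w_i\varpi^i)$.

Since $\det\Lambda_1=\varpi^i\det\Lambda$, the section (\ref{localsection}) on $Y_i$ is the pullback of the section above on $Y_0$. Its Euler class is therefore $\sum m_\mu[\{w:w(\bar x)=l_\mu\}]$. The $\mu$-th variety in this sum maps isomorphically onto a dense open subset of $\Gr_i(v_\mu)$. Hence $H_{\bar x}[\Gr_i(v)]=\sum m_\mu[\Gr_i(v_\mu)]$.
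\end{proof}

\begin{proposition}\label{localtrace}
The operator $H_{\bar x}$ is diagonalizable with integer eigenvalues, and
\[
\Tr\left(z^{H_{\bar x}}\circ\Fr^{\deg x};\,H_*(\cM(L))\right)=P_x(z).
\]
\end{proposition}

\begin{proof}
The map $\Fr^{\deg x}$ has degree $q_x^i$ on a variety of dimension $i$. By Lemmas \ref{homology} and \ref{commute}, the trace on $H_{2i}(\cM(L))$ is $q_x^i$ times the trace on $H_0(\cM(\varpi^{-i}L))$.

Suppose $2i<b$. Then this $H_0$ has one basis vector for each parity. The degree of the localized Euler class on $Y_0$ is the valuation of the resultant of the binary quadratic forms $w\wedge\alpha'w$ and $w\wedge\beta'w$. That resultant is a unit times the Gram determinant of $\alpha',\beta'$, so its valuation is $n-4i$. A modification changes parity. Thus $H_{\bar x}$ is $n-4i$ times the exchange of the two basis vectors. Frobenius exchanges them exactly when the quaternion algebra is nonsplit. The trace is $z^{n-4i}+\epsilon z^{4i-n}$.

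Suppose $2i=b$, and put $c'=c-b$. In the basis of (\ref{beta}), the section at $v_j$ is
\[
\left(-2w_1w_2,\ \varpi^{c'-j}w_1^2-\varpi^jw_2^2\right).
\]
It has a zero of multiplicity $c'-j$ in the direction of $v_{j+1}$, and a zero of multiplicity $j$ in the direction of $v_{j-1}$. By (\ref{ef}), $H_{\bar x}$ is $\mathbf e+\mathbf f$ acting on $\Sym^{c'}\C^2$. The ends of the apartment are the eigenlines of $\alpha$. So Frobenius fixes the path pointwise if $\xi=1$, and reverses it if $\xi=-1$. By Lemma \ref{sl2}, the trace is $\sum_j\xi^jz^{c'-2j}$.

Summing over $i$ gives (\ref{Px}).
\end{proof}

\subsection{The key identity}
For admissible $f$, Proposition \ref{Jsum} shows that $\J(f,s)$ is a Laurent polynomial in $q^s$.

\begin{theorem}\label{key}
If $f\in\sH^{\otimes3}$ is admissible, then
\[
\I_r(f)=(\log q)^{-r}\frac{d^r}{ds^r}\J(f,s)\Big|_{s=0}.
\]
\end{theorem}

\begin{proof}
All the homology in (\ref{kunneth}) has even degree, and Frobenius permutes the factors above each place $x$ cyclically. The trace of $z^H\circ\Fr$ on those factors is the trace of $z^{(\deg x)H_{\bar x}}\circ\Fr^{\deg x}$ on one of them. By Proposition \ref{localtrace},
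\[
\Tr\left(q^{sH}\circ\Fr;\,H_*(\cM_T)\right)=P_T(q^s).
\]
Differentiate $r$ times at $s=0$, and compare Propositions \ref{Jsum} and \ref{Isum}.
\end{proof}

\subsection{Test functions}
The hypothesis of Theorem \ref{main} enters its proof only through the next result.

\begin{proposition}\label{test}
Suppose there is no $K$ for which all three $\pi_i$ are $K$-dihedral. After reordering the $\pi_i$, there is an admissible $f=f_1\otimes f_2\otimes f_3$ such that $\lambda_\Pi(f)\neq0$ and each $f_i$ is divisible by a projector for $\pi_i$.
\end{proposition}

\begin{proof}
We begin with two observations about a binary form $T'\in\cT(D_2,D_3)$.

(A) Suppose $T'$ has a nontrivial zero over $F$. By Gauss's lemma, it is a product of two linear forms $(a_1,b_1)$ and $(a_2,b_2)$ with values in line bundles. Then $D_2+D_3=\mathrm{div}(a_1b_2)+\mathrm{div}(a_2b_1)$ is a sum of two effective divisors of equal degree.

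(B) Otherwise, $T'$ is generically a multiple of the norm form of a quadratic extension $K/F$. At a place $y$ inert in $K$, the valuations of its nonzero values all have the same parity. So the multiplicities of $y$ in $D_2$ and $D_3$ have the same parity. If a singular $T\in\cT(\bD)$ restricts to a twist of $T'$, then $T$ takes the same values as that restriction. In that case the multiplicity of $y$ in $D_1$ also has this parity.

Let $K_0$ be the constant quadratic extension of $F$. Reorder so that $\pi_2$ is not $K_0$-dihedral. Start with $f_i$ equal to a projector for $\pi_i$, chosen so that $f_1$ and $f_2$ involve disjoint sets of places.

If $\pi_i$ is not $K$-dihedral, strong multiplicity one gives infinitely many places $y$, inert in $K$, with $\lambda_{\pi_i}(h_y)\neq0$. To \emph{insert $K$ in slot $i$} means to multiply $f_i$ by such an $h_y$, for a place $y$ not yet involved in any $f_j$. From then on, in every triple $\bD$ occurring in $f$, the place $y$ has multiplicity $1$ in $D_i$ and multiplicity $0$ in the other two divisors. Insertions preserve condition (i) of Definition \ref{admissible} and the nonvanishing of $\lambda_\Pi(f)$. We make three rounds of them.

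First, insert each of the finitely many everywhere unramified $K$ in some slot. The hypothesis makes this possible.

Second, insert $K_0$ in slot $2$, using a place $y_0$ whose degree exceeds $\deg(D_2+D_3)$ for every triple occurring so far. Case (A) can no longer happen, and (B) applied to $y_0$ shows that $K\neq K_0$. So condition (iii) holds. We do not change $f_2$ or $f_3$ again.

Third, finitely many fields $K$ arise in (B) from the divisors occurring in $f_2$ and $f_3$. Insert each ramified one in slot $1$. This is possible because the unramified representation $\pi_1$ is not $K$-dihedral for any ramified $K$.

Every field arising in (B) has now been inserted in some slot. By (B), no $T\in\cT(\bD)$ is singular, so condition (ii) holds.
\end{proof}

\subsection{Proof of main theorems}

\begin{proof}[Proof of Theorem \ref{main}]
Both sides are symmetric in the $\pi_i$, so we may take $f$ as in Proposition \ref{test}. A projector for $\pi$ acts on finitely supported functions as the orthogonal projection onto $\C\phi_\pi$. By self-adjointness, it acts on all functions by the same formula. Proposition \ref{garrett} and (\ref{norm}) then give
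\[
\J(f,s)=\lambda_\Pi(f)\,\frac{\sL(\Pi,s+1/2)}{8q^{6\gamma}\prod_iL(\pi_i,\Ad,1)}.
\]
Now apply Theorem \ref{key} and Proposition \ref{Ispectral}, and divide by $\lambda_\Pi(f)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $\rho_i$ be the parameter of $\pi_i$. We claim that $\rho_1\otimes\rho_2\otimes\rho_3$ contains no character. If it did, then $\rho_1\otimes\rho_2$ would have a twist of $\rho_3$ as a constituent. In particular it would be reducible, so $\Ad\,\rho_1$ and $\Ad\,\rho_2$ would share a constituent. If that constituent had dimension $3$, then $\rho_1\otimes\rho_2$ would have constituents of dimensions $1$ and $3$ only. So the two adjoint representations would share a quadratic character $\eta_K$. Then $\rho_1$, $\rho_2$ and every irreducible two-dimensional constituent of $\rho_1\otimes\rho_2$ would be induced from $K$, contrary to the hypothesis.

The hypothesis also forces $g\geq2$, since otherwise every irreducible $\rho_i$ is induced from $K_0$. So $L(\Pi,s)$ is a nonconstant polynomial in $q^{-s}$. The functional equation and Deligne's Riemann hypothesis give real numbers $\vartheta_j$ with
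\[
\sL(\Pi,s+1/2)=\prod_{j=1}^{8\gamma}\left(q^s+q^{-s}-2\cos\vartheta_j\right).
\]
As in \cite[App.\ B]{YZ}, each factor is even in $s$, has nonnegative constant term, and has positive Taylor coefficients in all positive even degrees. Thus $\sL^{(r)}(\Pi,1/2)>0$ for every even $r$ which is at least the order of vanishing. Since $L(\pi_i,\Ad,1)>0$, the corollary follows from Theorem \ref{main}.
\end{proof}

\end{document}
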